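# Torus knots are Khovanov concordance minima

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth self-concordance of a torus knot induces an isomorphism on its Khovanov homology, reduced or unreduced, with any coefficients. Hence the Khovanov homology of $T(p,q)$ is a direct summand of that of every concordant knot. The same holds for all 1-bridge braids, and for integral equivariant $\mathfrak{gl}_M$ homology for every $M$.

## 1. Introduction

Following Lobb [L], call a knot $K$ a *global minimum* for a knot homology $H$ if every concordance from $K$ to a knot $J$ includes $H(K)$ in $H(J)$ as a direct summand. Composing a concordance with its reverse shows that this holds whenever all self-concordances of $K$ induce isomorphisms.

To my knowledge, the following are the only previous results for the Khovanov homology of nontrivial knots.

* Imori, Sano, Sato and Taniguchi [ISST] treated the two-strand torus knots, for all the theories $\mathrm{Kh}_{h,t}$ over a PID. Sano [S, Theorem 5.44] showed that the splitting respects his operator $e$.
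* Lobb [L] treated $T(4,5)$, for reduced rational Khovanov homology.

These proofs rely on instanton homology. We settle the question for all torus knots, without gauge theory.

**Theorem 1.** Let $K$ be a torus knot or a 1-bridge braid. More generally, let $K$ be one of the knots $K(a,b)$ of §4.2, or the reversed mirror image of one. For every $M\ge1$, every smooth self-concordance of $K$ induces a homotopy equivalence of the equivariant $\mathfrak{gl}_M$ complex of $K$ over $\mathbb Z[t_1,\dots,t_M]$.

**Corollary 2.** Each such $K$ is a global minimum for reduced and unreduced Khovanov homology, for every $\mathrm{Kh}_{h,t}$, and for every $\mathfrak{gl}_M$ homology, over any commutative ring.

The proof passes through $\mathfrak{gl}_N$ homology for large $N$. In §3 we construct operators that commute with concordance maps. In §§4–5 we show that a marked version of the homology of $K$ is torsion-free, and is rationally generated by one element under these operators. A self-concordance therefore acts on it as a scalar. In §6 we descend from $N$ to $M$.

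The even operators are the tautological classes of Gorsky, Hogancamp and Mellit [GHM], based on the $y$-ification of [GH]. Gorsky and Mellit [GM] computed their action on the HOMFLY-PT homology of $T(n,n+1)$. Sano [S] proved that they commute with concordances when $N=2$, and left general $N$ open. Like his proof, ours uses a normal form for the concordance and the simplicity of Reidemeister tangles. Section 4 adapts the parity recursions of [EH, Me, HM] to $\mathfrak{gl}_N$.

## 2. Background

### 2.1. Results we quote

Put $\Lambda=\mathbb Z[t_1,\dots,t_N]$ and $p(x)=x^N+t_1x^{N-1}+\dots+t_N=\prod_i(x-X_i)$. Dots have $q$-degree $-2$, and $t_i$ has $q$-degree $-2i$. We write $p[x_1,\dots,x_r]$ for divided differences. Commutators are graded.

**(F1) Foams** [RW, ETW]. A closed decorated foam $\mathsf F$ has evaluation
$$\langle \mathsf F\rangle_N=\sum_c \pm\,\mathrm{dec}(\mathsf F,c)\prod_{i<j}(X_i-X_j)^{-\chi(\mathsf F_{ij})/2}\in\Lambda .$$
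The sum is over colourings by the pigments $1,\dots,N$. The surface $\mathsf F_i$ consists of the facets containing $i$, and $\mathsf F_{ij}$ is the symmetric difference of $\mathsf F_i$ and $\mathsf F_j$. Unused pigments do not contribute to the sign.

The resulting state space $V_N(\Gamma)$ of a web is free over $\Lambda$, with a perfect evaluation pairing. Its rank is the number of colourings of $\Gamma$. If the $X_i$ are specialised to distinct complex numbers, it splits into lines indexed by the colourings, on which decorations act by evaluation. Morphism spaces between webs with boundary are state spaces of glued webs.

**(F2) Complexes** [ETW]. The positive and negative crossings are
$$q^{N-1}\big(\mathbb 1\xrightarrow{\rm zip}qB\big),\qquad q^{1-N}\big(q^{-1}B\xrightarrow{\rm unzip}\mathbb 1\big),$$
with the oriented resolution $\mathbb 1$ in homological degree $0$. The resulting complexes are functorial for link cobordisms, up to homotopy over $\Lambda$. Morse moves act by the evident foams, and Reidemeister moves by local homotopy equivalences. For $N=2$ one recovers Khovanov homology and, up to sign, its cobordism maps [BHPW].

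Unless we say "equivariant", we set all $t_i=0$. We write $C(D)$ and $H_N(D)$ for the complex and its homology.

**(F3) Simplicity** [ETW, §4]. Let $\tau,\tau'$ be the two sides of a Reidemeister move. The cohomology of $\mathrm{Hom}(C(\tau),C(\tau'))$ is that of an unlink, so it lies in homological degree $0$. The algebra $H^0\mathrm{End}(C(\tau))$ is generated by the boundary dots.

**(F4) Soergel bimodules** [MV, QR]. There is a monoidal functor from Bott–Samelson bimodules to foams, compatible with dots, zips and unzips. It is defined over $\mathbb Z$. Let $[\beta]$ be the Rouquier complex of a braid $\beta$, with $[\sigma_i]=(R\to qB_i)$ in degrees $0,1$. The functor takes $[\beta]$ to $q^{-(N-1)\mathrm{wr}(\beta)}C(\beta)$.

Over $\mathbb Q$, it takes the longest Soergel bimodule on $n\le N$ strands to the web that merges all strands and splits them again. The closure of this web has state space the equivariant cohomology of a partial flag variety:
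$$V=\Lambda_{\mathbb Q}[x_1,\dots,x_n]\big/\big(p[x_1],\,p[x_1,x_2],\dots,p[x_1,\dots,x_n]\big).$$

**(F5) Hogancamp's complexes** ([H]; see [HM, §2]). There are bounded complexes $Q_l$ of integral Bott–Samelson bimodules on $l$ strands, with $Q_1=(R\xrightarrow{x}R)$ in degrees $0,1$, having two properties.

* $Q_l[\sigma_i]\simeq Q_l\simeq[\sigma_i]Q_l$, up to $q$-shifts.
* For $L=\sigma_1\cdots\sigma_{l-1}\sigma_l^2\sigma_{l-1}\cdots\sigma_1$ there is an exact triangle
$$Q_{l+1}\to(\mathbb 1\sqcup Q_l)[L]\to\mathbb 1\sqcup Q_l\to,$$
up to $q$-shifts and even homological shifts. Its second map lowers homological degree by $2l$.

Our crossing convention is dual to that of [HM], and $Q_l$ is the dual of their $\mathbf K_l$.

### 2.2. Dot sliding and marked complexes

Each edge $e$ of a diagram carries a dot $x_e$. At a crossing, let $x_1,x_2$ be the incoming dots and $x_1',x_2'$ the outgoing dots, from left to right. Normalise signs so that both composites of zip and unzip equal $x_1-x_2'=x_1'-x_2$.

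A *passage* is one of the two strands through a crossing. To a passage from $e$ to $e'$ assign the backward arrow $\xi$ of the crossing complex, signed so that
$$[d,\xi]=x_{e'}-x_e .$$
The two passages of a crossing receive opposite operators. The $\xi$'s are odd, square to zero, anticommute, and commute with dots. Since $\xi$ has source or target $\mathbb 1$, we have $x_i\xi=x_i'\xi$ at its crossing. Hence, for any polynomial $P$,
$$\sum P[x_e,x_{e'}]\,\xi=0\quad\text{(sum over the two passages of a crossing).}\tag{1}$$
We also allow *dummy passages*, which subdivide an edge and have $\xi=0$. We give every component at least one passage.

For a marked edge $e$, put $\widehat C(D)=C(D)\otimes\bigwedge[\theta]$, with differential $d+x_e\theta$ and $\theta$ of bidegree $(1,2)$. Write $\widehat H_N(D)$ for its homology. Thus $\widehat C$ is obtained by inserting $Q_1$ at $e$. The dot $x_e$ acts as zero on $\widehat H_N$, and the projection $\widehat H_N\to H_N$ has image $\ker x_e$.

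*Sliding* the mark through a passage is realised by the isomorphism $1\pm\xi\theta$. It commutes with all dots, all $\xi$'s, and the projection. So a marked movie gives a map $\widehat f$ on $\widehat C$ lying over its usual map $f$. All this is defined equivariantly over $\mathbb Z$.

Finally, multiplication by $x_1-x_1'$ on $B$ defines a homogeneous chain map
$$\psi\colon C(\sigma)\to C(\sigma^{-1})$$
of homological degree $-2$. It is defined equivariantly and commutes with all dots and all $\xi$'s. (At the changed crossing, $\psi\xi=\xi\psi=0$.)

## 3. Operators that commute with concordances

In this section coefficients are rational.

Expand the equivariant differential of $\widehat C(D)$ in a homogeneous basis as $d+\sum t_id_i+\cdots$. The Bockstein operators $d_i$ act on $\widehat H_N(D)$ with bidegree $(1,2i)$. They commute with every map induced by an even equivariant chain map.

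For a finite cell complex $Y$, let $\mathcal A(Y)$ be the free graded-commutative dg algebra on its cellular chain complex, with $j$-cells in degree $-j$. If the components of $Y$ are contractible, then $\mathcal A(Y)$ has cohomology only in degree $0$.

To a link diagram $D$ associate a disjoint union of discs $Y_D$. It has a vertex $x_e$ for each edge, a 1-cell $\xi$ for each passage, and a 2-cell $\eta_i$ bounded by the $i$-th component. Fix $P=x^k$ with $k\ge2$. For a path $\gamma$ along the link, from $x$ to $x'$, put
$$\Xi(\gamma)=\sum_\gamma\xi,\qquad W(\gamma)=\sum_\gamma P[x_e,x_{e'}]\,\xi .$$
By acyclicity of the algebra of an interval, we can choose $G(\gamma)$ in that algebra with
$$dG(\gamma)=W(\gamma)-P[x,x']\,\Xi(\gamma).\tag{2}$$
Similarly, the sum $W$ over all passages is a cycle in $\mathcal A(Y_D)$. Choose a homogeneous $F\in\mathcal A(Y_D)$ with $dF=W$. It is unique up to a boundary.

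Let $\Xi_i=d\eta_i$, and define
$$CY(D)=\widehat C(D)[y_i],\qquad d_y=d+\sum y_i\Xi_i ,$$
with one variable $y_i$ of homological degree $2$ for each component. This is a dg module over $\mathcal A(Y_D)$, with $\eta_i$ acting as $-\partial/\partial y_i$. By (1), $W$ acts as zero. So $F$ acts as a chain map, and its action on homology is independent of choices. Dummy passages do not affect it, because collapsing their 1-cells takes $W$ to $W$.

For a knot, $\Xi_1$ acts as zero, so $CY(D)=\widehat C(D)[y]$ as a complex. Restricting $F$ to polynomials constant in $y$ defines an operator $F_k$ on $\widehat H_N(D)$, of bidegree $(-2,-2k)$. Let $\gamma$ run once around the knot from the marked dot $x$. We may take $F=G(\gamma)+P'(x)\eta$. Since $x$ acts as zero on $\widehat H_N$,
$$F\text{ acts on }\widehat H_N(D)[y]\text{ as }F_k\otimes1.\tag{3}$$

Call a movie *normal* if its Morse moves are births, merging saddles, splitting saddles and deaths, in that order, with a knot between the two kinds of saddle. Every concordance has a normal movie. Indeed, put minima first and maxima last, and begin the saddles with a spanning tree of the components. The Euler characteristic forces the remaining saddles to split.

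To mark a normal movie, carry a mark from each end to the middle knot, and join the two by slides. Keep the mark outside the disc in which each move takes place.

**Proposition 3.** The map on $\widehat H_N$ induced by a marked normal movie between knot diagrams commutes with all $F_k$ and $d_i$. This includes isotopies and slides. The crossing-change map $\psi$ also commutes with these operators.

*Proof.* The claims about $d_i$ and $\psi$ follow from §2.2. For the first half of the movie, we lift each move to a chain map of the complexes $CY$. Each lift will commute with $F$ on homology and reduce to the given map modulo the $y_i$. By (3), the composite for this half then commutes with $F_k$.

*Slides and births.* Extend the map $y$-linearly. A birth adds to $F$ a term $P'(x)\eta_{\rm new}$, which kills the image.

*Merging saddles.* Suppose components $1$ and $2$ merge. Compose the saddle map with $y_1,y_2\mapsto y$. This is a chain map because the new component has $\Xi=\Xi_1+\Xi_2$.

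Cut the two components at the saddle to get paths $\gamma_1,\gamma_2$. Let $u,u'$ be the dots at the saddle before the move, and $x,x'$ those after it. By (2), we may take the relevant parts of $F$, before and after, to be
$$G(\gamma_1)+G(\gamma_2)+P'(u)\eta_1+P'(u')\eta_2,\qquad G(\gamma_1)+G(\gamma_2)+P[x,x']\eta .$$
All four dots agree on the saddle. By the chain rule, the lift intertwines these two operators.

*Reidemeister moves, local step.* Let $\varphi\colon C(\tau)\to C(\tau')$ be the local map, and let $\gamma_1,\dots,\gamma_r$ be the strands of $\tau$. Put
$$\Delta_j=x_j^{\rm out}-x_j^{\rm in},\qquad P_j=P[x_j^{\rm in},x_j^{\rm out}].$$
Adjoin variables $z_j$ of degree $2$, and set
$$d_z=d+\sum z_j\Xi(\gamma_j),\qquad \mathbf G=\sum\big(G(\gamma_j)-P_j\,\partial_{z_j}\big).$$
Define $d_z'$ and $\mathbf G'$ likewise for $\tau'$. By (1) and (2), $[d_z,\mathbf G]=0$ and $[d_z',\mathbf G']=0$.

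Both $d_z$ and $d_z'$ square to the central element $\sum z_j\Delta_j$. They therefore make $\mathcal H=\mathrm{Hom}(C(\tau),C(\tau'))[z]$ a complex. Filtering by degree in $z$ and using (F3), we see that $\mathcal H$ and its subcomplex $(z)\mathcal H$ have cohomology only in nonnegative even degrees. So $\varphi$ lifts to a cycle $\tilde\varphi(z)\in\mathcal H^0$. The commutator $\mathbf G'\tilde\varphi-\tilde\varphi\mathbf G$ is $z$-linear and closed, of degree $-2$. It is therefore the boundary of some $h\in\mathcal H$.

*Reidemeister moves, global step.* Let $\gamma_j$ lie on component $i(j)$. Substituting $z_j=y_{i(j)}$ gives a chain map $\tilde\varphi(y)\colon CY(D)\to CY(D')$. We show that it commutes with $F$ on homology.

Form $Y^\circ$ from $Y_D$ by replacing each $\gamma_j$ by a single 1-cell $\omega_j$. The result is the same for $D'$. Write $\Xi_i^\circ$ for the boundaries of its 2-cells. Choose $G^\circ\in\mathcal A(Y^\circ)$ with $dG^\circ=W_{\rm out}+\sum P_j\omega_j$, where $W_{\rm out}$ is the sum over passages outside $\tau$. Define
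$$\mathcal M=\widehat C(D)[y,z]\otimes\textstyle\bigwedge[\omega_1,\dots,\omega_r],$$
$$\partial=d+\sum\Delta_j\partial_{\omega_j}+\sum z_j\big(\Xi(\gamma_j)-\omega_j\big)+\sum y_i\Xi_i^\circ .$$
This is a dg module over $\mathcal A(Y^\circ)$. We have $[\partial,\mathbf G]=-\sum P_j\omega_j$, and $W_{\rm out}$ acts as zero. So $\mathbf G+G^\circ$ is a chain map.

Define $\mathcal M'$ in the same way for $D'$. The local maps $\tilde\varphi(z)$ and $h$ graded-commute with $\mathcal A(Y^\circ)$. Hence $\tilde\varphi(z)\colon\mathcal M\to\mathcal M'$ is a chain map that intertwines $\mathbf G+G^\circ$ and $\mathbf G'+G^\circ$ up to the homotopy $h$.

In the variables $\bar\omega_j=\omega_j-\Xi(\gamma_j)$, the complex $\mathcal M$ is $CY(D)[z]\otimes\bigwedge[\bar\omega]$, with differential $d_y+\sum(y_{i(j)}-z_j)\bar\omega_j$. This is a Koszul complex on a regular sequence. Thus
$$\iota\colon CY(D)\to\mathcal M,\qquad v\mapsto\bar\omega_1\cdots\bar\omega_r\,v$$
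is a quasi-isomorphism, up to a shift. On its image, $\partial_{z_j}$ vanishes and $\omega_j$ acts as $\Xi(\gamma_j)$. So $(\mathbf G+G^\circ)\iota=\iota F$ for the permissible choice
$$F=\sum G(\gamma_j)+G^\circ|_{\omega_j=\Xi(\gamma_j)}.$$

Let $\pi'\colon\mathcal M'\to CY(D')$ set $z_j=y_{i(j)}$ and take the coefficient of $\omega_1\cdots\omega_r$. It is a chain map left inverse to $\iota'$, hence inverse to $\iota'$ on homology. Since $\tilde\varphi(y)=\pi'\,\tilde\varphi(z)\,\iota$, the claim follows.

*The second half.* Take linear duals of the complexes $\widehat C$ and signed transposes of all operators. Read backwards, the second half consists of slides, Reidemeister moves, births and merges. The argument above used only (1), (F3), the dot-sliding relations, locality of the maps, and equality of the dots on a saddle. These all survive transposition, with local complexes viewed in the opposite foam category. So the transposed map commutes with the transpose of $F_k$. ∎

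## 4. Surjective crossing changes

In this section coefficients are integral.

Call a family of bigraded groups indexed by $N$ *pure of weight* $\nu\in\mathbb Z/4$ if there is a constant $c$ with the following property. For all large $N$, the group is free and supported in bidegrees
$$(h,\;N\alpha+j),\qquad \alpha\in\mathbb Z,\quad |j|\le c,\quad 2h+\alpha\equiv\nu \pmod 4 .$$
The shift $q^N$ adds $1$ to the weight, and an odd homological shift adds $2$. Even homological shifts and $q$-shifts independent of $N$ preserve the weight, and we suppress them. Degree-preserving maps between pure families of different weights vanish for large $N$. An extension of pure families of the same weight is pure.

### 4.1. An exact sequence

A *θ-graph* $\Theta\subset S^3$ has two vertices $v_\pm$, a *spine* running from $v_-$ to $v_+$, and $l\ge1$ *thin edges* running from $v_+$ to $v_-$. We consider these up to ambient isotopy, with non-rigid vertices.

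Removing a regular neighbourhood of the spine leaves an upward $(l,l)$-tangle $\tau$. It is well defined up to isotopy and multiplication by braids at the top and bottom. Let $\lambda(\tau)$ be the signed number of crossings between distinct strands. Put
$$\widehat H(\Theta)=q^{-N\lambda(\tau)}H\big(\text{closure of }Q_l\,C(\tau)\big).$$
By (F4) and (F5), this is independent of $\tau$, up to suppressed shifts. For $l=1$ it is $\widehat H_N$ of the knot $\Theta$.

Suppose $\Theta_+$ and $\Theta_-$ differ by passing a thin edge through the spine. Seen from above, the edge passes the upward spine counterclockwise in $\Theta_+$ and clockwise in $\Theta_-$. At the singular moment, cut the edge where it meets the spine. Extend its first half along the spine to $v_-$, and its second half along the spine to $v_+$. This gives a θ-graph $\Theta_0$ with $l+1$ thin edges.

At the singular moment, this edge and the spine form a knot with one double point. Let $\mu$ be the linking number of its oriented smoothing.

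**Lemma 4.** There is a long exact sequence
$$\cdots\to q^{(2\mu-1)N}\widehat H(\Theta_0)\to q^{-2N}\widehat H(\Theta_+)\to\widehat H(\Theta_-)\to\cdots\tag{4}$$
whose connecting map has homological degree one. Moreover:

(a) If $\Theta_0$ is obtained from $\Theta$ by adding a thin edge parallel to the spine, there is such a sequence with $\Theta_\pm=\Theta$ and $\mu=0$.

(b) If $l=1$ and the second map in (4) is onto, then so is $\psi\colon\widehat H_N(\Theta_+)\to\widehat H_N(\Theta_-)$, for suitable diagrams.

*Proof.* Take a neighbourhood of the spine that contains a short piece of the passing edge, placed parallel to the spine in $\Theta_-$. The complementary tangle $\tau_0$ represents $\Theta_0$. Closing its first strand gives a tangle $\tau_-$ for $\Theta_-$. In $\Theta_+$ the piece makes one more positive turn around the spine. So closing the first strand of $L\tau_0$ gives a tangle $\tau_+$ for $\Theta_+$.

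Exactly two of the $2l$ crossings of $L$ are self-crossings of $\tau_+$. Hence $\lambda(\tau_+)-2l=\lambda(\tau_-)-2$.

The difference $\lambda(\tau_0)-\lambda(\tau_-)$ counts the crossings between the two halves of the cut edge. Deleting the other strands, adding one positive crossing and closing up gives the smoothed link. So this difference is $2\mu-1$. Now (4) follows from the triangle in (F5).

For (a), take $\tau_0=\sigma_1^{-1}(\mathbb 1\sqcup\tau)$. Then $\tau_-$ is isotopic to $\tau$, the tangle $\tau_+$ is a braid times $\tau$, and $\lambda(\tau_0)-\lambda(\tau_-)=-1$.

For (b), multiply the map in (F5) by $[\sigma^{-1}]$ to get a map $(\mathbb 1\sqcup Q_1)[\sigma]\to(\mathbb 1\sqcup Q_1)[\sigma^{-1}]$ of degree $-2$. From $[\sigma^2]\simeq(R\to B\xrightarrow{x_1-x_1'}B)$ we obtain
$$\mathcal E:=\mathrm{Hom}([\sigma],[\sigma^{-1}])\simeq\big(R\xrightarrow{0}R\xrightarrow{x_1-x_2}R\big)$$
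in degrees $-2,-1,0$, with the first $R$ generated by $\psi$. Inserting $Q_1$ in source and target gives a complex quasi-isomorphic to $\mathcal E/x_2\oplus(\mathcal E/x_2)[-1]$. Its cohomology in degree $-2$ is $\mathbb Z[x_1]\psi$. So our map is $\psi$ precomposed with a polynomial in a dot. ∎

### 4.2. Segments on the Heegaard torus

Write $S^3=U_-\cup(\Sigma\times[-1,1])\cup U_+$, where $\Sigma=\mathbb R^2/\mathbb Z^2$ and the middle piece has the product orientation. Let $O\in\Sigma$ be the origin. The vertical circle through $O$ bounds a disc $D_+$ in the solid torus $U_+$. The horizontal circle through $O$ bounds a disc $D_-$ in $U_-$. Let $v_\pm$ be the centres of these discs. As spine take $O\times[-1,1]$ together with a radius of each disc.

For $a,b>0$, let $s(a,b)$ be the segment from $(0,-b)$ to $(a,0)$, and suppose it contains no lattice point. Project it to $\Sigma$, and let its height decrease linearly from $1$ to $-1$. Join its ends to $v_+$ and $v_-$ by radii. This is a thin edge. **We define $K(a,b)$ to be the union of this edge and the spine.** Put
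$$\delta(a,b)=\#\{(i,j)\in\mathbb Z_{>0}^2: i/a+j/b<1\}.$$

The knot type is unchanged while the segment moves without meeting lattice points. It is also unchanged when an endpoint passes a lattice point. In that event the thin edge only swings past the spine along a radius at $v_+$ or $v_-$, and that radius can be shrunk into the vertex.

For coprime $n,n'>0$ and small $\epsilon$, the knot $K(n-\epsilon,n'-\epsilon)$ is the positive torus knot $T(n,n')$, and $2\delta=(n-1)(n'-1)$.

A *configuration* is a nonempty finite set of such segments, with a common irrational slope and pairwise disjoint images in $\Sigma$. It defines a θ-graph. Since the images are embedded and disjoint, the choice of heights along them does not affect this graph.

**Proposition 5.** For a configuration $\Theta=\{s(a_r,b_r)\}$, the family $\widehat H(\Theta)$ is pure of weight $\sum_r(2\delta(a_r,b_r)-1)$.

*Proof.* We induct on the total number of lattice points in the closed triangles bounded by the segments and the axes.

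Decrease all $b_r$ at the same rate, keeping the slope fixed. This translates all segments by the same vector and shortens them, so they stay disjoint in $\Sigma$. Stop when a lattice point is first met. By disjointness and irrationality, there is exactly one such point, on exactly one segment. There are three cases.

*An endpoint of a nondegenerate segment meets the point.* Passing the point is an isotopy, as above. It preserves each $\delta$ and lowers the count.

*A segment shrinks to the origin.* Just beforehand, its edge is parallel to the spine and has $\delta=0$. If it is the only edge, then $\Theta$ is the unknot. Its $\widehat H_N$ is free on generators in bidegrees $(0,1-N)$ and $(1,N+1)$, so it has weight $-1$.

Otherwise, the remaining configuration is pure by induction, of weight $\nu$ say. In Lemma 4(a) the second map goes from weight $\nu-2$ to weight $\nu$, so it vanishes. Thus $q^{-N}\widehat H(\Theta)$ is an extension of pure families of weights $\nu-2$ and $\nu+2$, which agree modulo $4$. Hence $\widehat H(\Theta)$ is pure of weight $\nu-1$.

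*The interior of a segment meets a point $(i,-j)$.* The graphs before and after are $\Theta_+=\Theta$ and $\Theta_-$. Just afterwards, delete from the segment the short piece between the two grid lines through $(i,-j)$. The two remaining pieces are lattice translates of segments of the allowed form. Together with the other segments they form a configuration, whose graph is $\Theta_0$. The induction hypothesis applies to $\Theta_-$ and to $\Theta_0$.

Let $\delta_\pm$ be the values of $\delta$ for the segment before and after, and let $\delta',\delta''$ be those of the two pieces. Removing an $i\times j$ rectangle of lattice points gives
$$\delta_+=\delta_-+1=\delta'+\delta''+ij .$$
The components of the smoothed link lie in complementary solid tori, with winding numbers $i$ and $j$. So $\mu=ij$, and
$$(2\mu-1)+(2\delta'-1)+(2\delta''-1)=2\delta_+-3=2\delta_--1 .$$
The outer terms of (4) therefore have the same weight. The connecting map vanishes for large $N$, so (4) breaks into short exact sequences. It follows that $\widehat H(\Theta_+)$ is pure of the stated weight. ∎

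**Corollary 6.** Let $K=K(a,b)$ and $K'=K(a',b')$, with $a<a'$ and $b<b'$. For all large $N$ there is a homogeneous surjection
$$\widehat H_N(K';\mathbb Q)\to\widehat H_N(K;\mathbb Q)$$
that commutes with all $F_k$ and $d_i$, and lowers homological degree by $2\delta(a',b')-2\delta(a,b)$.

*Proof.* Decrease $(a',b')$ to $(a,b)$ along a generic monotone path. The segment meets finitely many lattice points, one at a time, and has irrational slope at those moments. Endpoint crossings are isotopies. Each interior crossing lowers $\delta$ by one and is the last case of the preceding proof, with $l=1$. There (4) is short exact, so $\psi$ is onto by Lemma 4(b). Compose these maps and apply Proposition 3. ∎

A *1-bridge braid* is the union of an arc in the boundary of a standard solid torus, transverse to the meridians, and a chord of a meridian disc.

**Lemma 7.** Every 1-bridge braid, and so every torus knot, is some $K(a,b)$ or the reversed mirror image of one.

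*Proof.* After a rotation of $S^3$, the oriented arc lifts to the graph of a function $g$ on $[0,w]$, with $w$ a positive integer. The arc is embedded exactly when, for $1\le i\le w$, the difference $g(u+i)-g(u)$ stays in an interval $(m_i,m_i+1)$ with $m_i\in\mathbb Z$.

The assignment $g(i)\mapsto g(i+1)$ extends to an increasing homeomorphism $\phi$ of $\mathbb R$ commuting with integer translations. For $1\le i,j\le w$, iteration gives
$$jm_i<\phi^{ij}(g(0))-g(0)<i(m_j+1).$$
Hence there is an irrational $\rho$ with $m_i<i\rho<m_i+1$ for all $i$. Linear interpolation straightens the arc to slope $\rho$ through embedded arcs. If $\rho>0$, the knot is $K(w-\epsilon,\rho w)$. If $\rho<0$, apply this to its reversed mirror image. ∎

## 5. The homology has one generator

Coefficients are rational again.

**Lemma 8.** Let $2\le n\le N$. Let $D$ be the closure of $\beta=(\sigma_1\cdots\sigma_{n-1})^{mn+1}$, which has $\ell=(n-1)(mn+1)$ crossings. There is a homogeneous $g\in\widehat H_N(D)$ such that every class of homological degree at least $\ell-2m+2$ lies in the subspace generated from $g$ by
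$$F_2,\dots,F_n,\ d_{N-n+1},\dots,d_N.\tag{5}$$

*Proof.* We suppress $q$-shifts. Let $R=\mathbb Q[x_1,\dots,x_n]$, and let
$$S=\mathbb Q[x,x']\Big/\Big(\sum_j (x_j')^k-\sum_j x_j^k:1\le k\le n\Big)$$
be the longest Soergel bimodule. Soergel bimodules form a full subcategory of graded $S$-modules.

*Step 1: a free resolution of $[\beta]$, as in [GHM].* Let $\gamma_j$ be the strand from $x_j$ to $x'_{w(j)}$, and put $P_k=x^k$. Consider the graded-commutative dg algebra $\mathcal T=S[\omega_1,\dots,\omega_n,u_1,\dots,u_n]$, where
$$|\omega_j|=-1,\quad d\omega_j=x'_{w(j)}-x_j,\qquad |u_k|=-2,\quad du_k=\sum_jP_k[x_j,x'_{w(j)}]\,\omega_j .$$
By Tate's theorem on nested complete intersections [T, Theorem 4], $\mathcal T$ is an $S$-free resolution of $R_w=S/(x'_{w(j)}-x_j)_j$.

By (1) and (2), $\mathcal T$ acts on $[\beta]$ through
$$\omega_j\mapsto\Xi(\gamma_j),\qquad u_k\mapsto-\sum_jG_k(\gamma_j).$$
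Here $G_k$ is $G$ for the polynomial $P_k$, and $G_1=0$.

Each $[\sigma_i]$ resolves the corresponding permutation bimodule, and all these bimodules are free on either side. So the cohomology of $[\beta]$ is $R_w$, in degree $\ell$, generated by $1\otimes\cdots\otimes1$. Acting on this element gives a $\mathcal T$-linear quasi-isomorphism $\mathcal T[-\ell]\to[\beta]$.

*Step 2: the top degrees are free (compare [AH]).* We claim that $[\beta]$ is homotopy equivalent to a bounded complex $Z$ of Soergel bimodules whose terms in degrees $>\ell-2m$ are $S$-free.

For this step, shift every complex to have top degree $0$. The minimal complex $\mathsf H$ of the half twist has top term $S$ [EW, §6]. Also $S\otimes_R\mathsf H\simeq S$, and $Z^j\otimes_RS$ is $S$-free for any Soergel bimodule $Z^j$.

Suppose a complex $Z$ is free in degrees $>-r$. Filter $Z\otimes\mathsf H$ by the pieces $Z^j\otimes\mathsf H$, and simplify those with $j>-r$ to free modules in degree $j$. The result is free in degrees $>-r-1$. Since $\beta$ is $\sigma_1\cdots\sigma_{n-1}$ times $2m$ half twists, the claim follows.

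*Step 3: closing up.* The subcomplex $Z^{>\ell-2m}$ is a bounded complex of free $S$-modules. Its map to $[\beta]$ therefore factors through $\mathcal T[-\ell]$, up to homotopy.

Apply the functor of (F4), close the braid, and mark $x_1$. The marked closure of $Z/Z^{>\ell-2m}$ lies in degrees $\le\ell-2m+1$. Hence the homology of the marked closure of $\mathcal T[-\ell]$ maps onto $\widehat H_N(D)$ in degrees $\ge\ell-2m+2$.

*Step 4: the homology of this closure.* Equivariantly, the marked closure of $\mathcal T$ is $V[\omega,u,\theta]$, with $x'=x$. As $w$ is an $n$-cycle, $R[\omega,u_1]=\mathcal A(Y)$ for an $n$-gon $Y$ with 2-cell $u_1$.

For $k\ge2$, choose a homogeneous $G_k^\circ\in\mathcal A(Y)$ with $dG_k^\circ=du_k$, and put $v_k=G_k^\circ-u_k$. Then $v_k$ is a cycle. It acts on $\widehat C(D)$ as $G^\circ_k+\sum_jG_k(\gamma_j)$, which represents $F_k$. Moreover, as complexes,
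$$V[\omega,u,\theta]=E[v_2,\dots,v_n],\qquad E=V\otimes_R\mathcal A(Y)[\theta].$$

Up to a shift, $\mathcal A(Y)[\theta]$ is an $R$-free resolution of $\mathbb Q$. The relations defining $V$ form a regular sequence, and at $x=0$ they become $t_N,\dots,t_{N-n+1}$. So $E$, a bounded above complex of free $\Lambda_{\mathbb Q}$-modules, is homotopy equivalent to a shift of the Koszul complex on these $n$ variables.

At $t=0$, the homology of $E$ is thus an exterior algebra on $n$ generators. The Bocksteins $d_{N-n+1},\dots,d_N$ act on it as the contractions, so they generate it from its top exterior class. The map to $\widehat C(D)$ is equivariant and intertwines $v_k$ with $F_k$. Take $g$ to be the image of that class. ∎

**Theorem 9.** Let $K=K(a,b)$. For all large $N$, the group $\widehat H_N(K;\mathbb Z)$ is free, and $\widehat H_N(K;\mathbb Q)$ is generated by one homogeneous element under the $F_k$ and $d_i$. A marked normal movie from a diagram of $K$ to itself acts on $\widehat H_N(K;\mathbb Z)$ as multiplication by an integer.

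*Proof.* Freeness is Proposition 5.

Fix an integer $n>\max(a,1)$. The homological degrees of $\widehat H_N(K)$ are bounded below independently of $N$. Choose $m$ so large that $mn>b$ and that all these degrees $h$ satisfy
$$h-(n-1)-2\delta(a,b)\ge-2m+2 .$$
Then take $N\ge2n$ large enough for Corollary 6 with $K'=T(n,mn+1)$. A class of degree $h$ for $K$ lifts to a class of degree $h+\ell-(n-1)-2\delta(a,b)$ for $K'$. Lemma 8 applies to the lift. So the image $g_K$ of $g$ generates $\widehat H_N(K;\mathbb Q)$ under the operators (5).

A nonempty word in these operators with homological degree zero has $r>0$ letters $F_k$ and $2r$ letters $d_i$. Its $q$-degree is at least $4r(N-n+1)-2rn>0$. Hence $g_K$ spans its bidegree.

A concordance map preserves bidegree, so it multiplies $g_K$ by a scalar. By Proposition 3, it acts as that scalar on all of $\widehat H_N(K;\mathbb Q)$. Freeness gives the integral statement. ∎

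## 6. Descent to $\mathfrak{gl}_M$

The next lemma is a case of the Rose–Wedrich decomposition [RoW]. We prove it because we need cobordism maps and arbitrary characteristic.

**Lemma 10.** Let $\Bbbk$ be a field and $1\le M<N$. Assume that $M=1$ or that $N-M$ is even. Specialise the $\mathfrak{gl}_N$ theory over $\Bbbk$ at $p(x)=x^M(x+1)^{N-M}$. The generalised kernel of $x$ on the homology of a knot diagram $D$ is then isomorphic to $H_M(D;\Bbbk)$. Under this isomorphism, a self-concordance acts by its $\mathfrak{gl}_M$ map times a unit of $\Bbbk[x]/(x^M)$.

*Proof.* First work over $\mathcal O=\mathbb Z[X_1,\dots,X_N][(X_i-X_j)^{-1}:i\le M<j]$. Let $\varepsilon\in\mathcal O[x]/(p)$ be the idempotent with $\varepsilon(X_i)=1$ for $i\le M$ and $\varepsilon(X_j)=0$ for $j>M$. To decorate a facet by a function of $x$ will mean to use the product of that function over the pigments of the facet. Let $\varepsilon\mathsf F$ be the foam $\mathsf F$ with every facet decorated by $\varepsilon$.

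For closed $\mathsf F$, only pigments $\le M$ contribute to $\langle\varepsilon\mathsf F\rangle_N$, and $\mathsf F_{ij}=\mathsf F_i$ for $i\le M<j$. Set $X_j=-1$ for $j>M$. Each term of (F1) becomes the corresponding $\mathfrak{gl}_M$ term multiplied by
$$\prod_{i\le M}(1+X_i)^{-(N-M)\chi(\mathsf F_i)/2}.$$
Put $v(x)=(1+x)^{(N-M)/2}$. If $M=1$, put $v=1$ instead: there are then no denominators, and we can set $X_1=0$ at once.

For a foam $\mathsf F$ with source web $\Gamma_0$, define $\Phi\mathsf F$ by adding a decoration whose value on each colouring is
$$\prod_{i\le M}v(X_i)^{-\chi(\mathsf F_i,\;\mathsf F_i\cap\Gamma_0)}.$$
To construct it, triangulate $\mathsf F$. For each open simplex outside $\Gamma_0$, decorate the thickest facet containing it by $v^{-1}$ or $v$, according as the dimension is even or odd.

This decoration is invertible. The relative Euler characteristic is additive under vertical and horizontal gluing, so $\Phi$ respects both. It fixes identities, zips and unzips. After setting $X_1=\dots=X_M=0$ and passing to $\Bbbk$, we have
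$$\langle\varepsilon\mathsf F\rangle_N=\langle\Phi\mathsf F\rangle_M\quad\text{for closed }\mathsf F.\tag{6}$$
Here webs and foams with labels greater than $M$ count as zero in the $\mathfrak{gl}_M$ theory.

Let $V^0(\Gamma)$ be the image of $\varepsilon\,\mathrm{id}_\Gamma$ on the state space. It is projective over the domain $\mathcal O$. Computing at a generic complex point with (F1), its rank equals that of $V_M(\Gamma)$.

Over $\Bbbk$, equation (6) and perfectness of the $\mathfrak{gl}_M$ pairing show that $\varepsilon\mathsf F\mapsto\Phi\mathsf F$ is a well-defined surjection from a subspace of $V^0(\Gamma)$ onto $V_M(\Gamma)$. By the rank equality it is an isomorphism $V^0(\Gamma)\cong V_M(\Gamma)$. The same applies to morphism spaces of webs with boundary, compatibly with gluing.

For a link or tangle diagram, let $C^0$ be the summand of the specialised complex on which all dots are nilpotent. We have just identified $C^0$ with the $\mathfrak{gl}_M$ complex. A summand on which two consecutive edges of a strand have different generalised eigenvalues is contractible, because $x_{e'}-x_e$ is invertible and null-homotopic there. This proves the first assertion.

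Dots slide along a connected cobordism. So the concordance acts on $H(C^0)$ by the composite of the $C^0$-components of its elementary maps. For a Morse move, $\Phi$ changes the foam by an invertible decoration. For a Reidemeister move, the $C^0$-component is a local homotopy equivalence, by the preceding paragraph and because the map commutes with boundary dots. By (F3), it differs from the standard $\mathfrak{gl}_M$ map by an invertible polynomial in the dots. Sliding all these factors to one end of the concordance proves the second assertion. ∎

**Proof of Theorem 1.** We first show that self-concordances act invertibly on $H_M(K;\Bbbk)$, for every field $\Bbbk$. Passing to the reversed mirror image dualises the homology and transposes the maps. By Lemma 7 we may therefore assume $K=K(a,b)$.

Choose a marked normal movie for the concordance. Choose $N>M$ large enough for Theorem 9, with $N-M$ even, and let $f$ be the induced $\mathfrak{gl}_N$ map. By Theorem 9 and universal coefficients, $\widehat f$ acts on $\widehat H_N(K;\Bbbk)$ as a scalar $\kappa$. So $f$ acts as $\kappa$ on $\ker x\subset H_N(K;\Bbbk)$.

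Decompose $H_N(K;\Bbbk)$ into the part where $f$ is nilpotent and the part where $f$ is invertible. Both parts are preserved by the nilpotent operator $x$. So each part, if nonzero, meets $\ker x$ nontrivially. Therefore $f$ is invertible if $\kappa\ne0$, and nilpotent if $\kappa=0$.

Now pass to a minimal model $H_N(K;\Bbbk)\otimes\Bbbk[t_1,\dots,t_N]$ of the equivariant complex. Order its generators by $q$-degree. The equivariant map is block triangular, with diagonal blocks given by the map at $t=0$. So it too is invertible if $\kappa\neq0$ and nilpotent if $\kappa=0$, as is each of its specialisations.

The $\mathfrak{gl}_1$ homology of every link is one-dimensional, and every elementary cobordism acts invertibly on it. Lemma 10, with $1$ in place of $M$, therefore rules out the nilpotent case. Lemma 10 for the given $M$ now shows that the concordance acts invertibly on $H_M(K;\Bbbk)$.

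The cone of the integral $\mathfrak{gl}_M$ map is a bounded complex of finitely generated free groups. It is acyclic over every field, hence contractible. By the graded Nakayama lemma, the equivariant cone is contractible too. ∎

**Proof of Corollary 2.** Homotopy equivalences survive base change, which gives the $\mathfrak{gl}_M$ statement. By the case $M=2$ and (F2), self-concordances induce isomorphisms on integral Khovanov homology. Graded Nakayama extends this to the universal complex over $\mathbb Z[h,t]$, and hence to all its specialisations.

A basepointed self-concordance gives a quasi-isomorphism of bounded complexes of free $\mathbb Z[x]/(x^2)$-modules. It is thus a homotopy equivalence over that ring, so it induces an isomorphism on reduced homology with any coefficients.

Finally, let $\mathcal C\colon K\to J$ be a concordance, with reverse $\overline{\mathcal C}$. In each of these theories, $H(\overline{\mathcal C}\circ\mathcal C)^{-1}H(\overline{\mathcal C})$ is a left inverse of $H(\mathcal C)$. ∎

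## References

[AH] M. Abel, M. Hogancamp, *Categorified Young symmetrizers and stable homology of torus links II*, Selecta Math. 23 (2017).

[BHPW] A. Beliakova, M. Hogancamp, K. Putyra, S. Wehrli, *On the functoriality of sl(2) tangle homology*, Algebr. Geom. Topol. 23 (2023).

[EH] B. Elias, M. Hogancamp, *On the computation of torus link homology*, Compos. Math. 155 (2019).

[ETW] M. Ehrig, D. Tubbenhauer, P. Wedrich, *Functoriality of colored link homologies*, Proc. Lond. Math. Soc. 117 (2018).

[EW] B. Elias, G. Williamson, *The Hodge theory of Soergel bimodules*, Ann. of Math. 180 (2014).

[GH] E. Gorsky, M. Hogancamp, *Hilbert schemes and y-ification of Khovanov–Rozansky homology*, Geom. Topol. 26 (2022).

[GHM] E. Gorsky, M. Hogancamp, A. Mellit, *Tautological classes and symmetry in Khovanov–Rozansky homology*, arXiv:2103.01212.

[GM] E. Gorsky, A. Mellit, *Tautological classes for (n,n+1) torus knots*, arXiv:2601.16877.

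[H] M. Hogancamp, *Categorified Young symmetrizers and stable homology of torus links*, Geom. Topol. 22 (2018).

[HM] M. Hogancamp, A. Mellit, *Torus link homology*, arXiv:1909.00418.

[ISST] H. Imori, T. Sano, K. Sato, M. Taniguchi, *Cobordism maps in Khovanov homology and singular instanton homology II*, arXiv:2510.09399.

[L] A. Lobb, *Khovanov concordance minima and the (4,5) torus knot*, arXiv:2602.12692.

[Me] A. Mellit, *Homology of torus knots*, Geom. Topol. 26 (2022).

[MV] M. Mackaay, P. Vaz, *The diagrammatic Soergel category and sl(N)-foams, for N > 3*, arXiv:0911.2485.

[QR] H. Queffelec, D. Rose, *The sl(n) foam 2-category: a combinatorial formulation of Khovanov–Rozansky homology via categorical skew Howe duality*, Adv. Math. 302 (2016).

[RoW] D. Rose, P. Wedrich, *Deformations of colored sl(N) link homologies via foams*, Geom. Topol. 20 (2016).

[RW] L.-H. Robert, E. Wagner, *A closed formula for the evaluation of foams*, Quantum Topol. 11 (2020).

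[S] T. Sano, *y-ified Khovanov homology, Koszul duality, and knot concordance*, arXiv:2612.02249.

[T] J. Tate, *Homology of Noetherian rings and local rings*, Illinois J. Math. 1 (1957).
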